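\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{exa}{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Two-sided estimates and logarithmic derivatives of densities for
stochastic differential equations with singular stable jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stochastic differential equations with smooth coefficients and invertible jumps, driven by a pure-jump noise of stable type. The spectral measure is non-degenerate but otherwise arbitrary, so the noise may consist of independent one-dimensional components. For every index $\alpha\in(0,2)$ we prove matching upper and lower bounds for the transition density in small time, uniformly over pairs of points at bounded distance. The bound is a finite sum of integrals over paths with boundedly many jumps. In the same region, every logarithmic derivative of order $k$ in the initial point, the terminal point and the parameter is at most $Ct^{-k/\alpha}$. This gives Bismut--Elworthy--Li formulae of all orders with pointwise bounds on the optimal weights.
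\end{abstract}

\section{Introduction}

The Bismut--Elworthy--Li formula \cite{Bi2,EL} writes a derivative of $\E[f(x_t)]$ as $\E[f(x_t)\Gamma]$, with a weight $\Gamma$ that does not depend on $f$. All first order weights have the same conditional expectation given $x_t=y$, namely the logarithmic derivative of the density $p_t(x,y)$, and this is the weight of least variance. For elliptic diffusions both objects are understood pointwise: the density satisfies two-sided Gaussian bounds \cite{Ar}, and its logarithmic derivatives satisfy the corresponding estimates \cite{Sh,CLW}. See \cite{LY} for recent progress beyond the elliptic case.

For equations with jumps, Takeuchi \cite{Ta} obtained weights for the derivatives in the initial point and in a parameter, when the L\'evy measure has a differentiable density. Other integration by parts formulae are given in \cite{Bi1,HPZ,Zh}. Such formulae control the logarithmic derivative in the mean, which says little about its value at a given point $y$. Pointwise estimates are known when the L\'evy measure is comparable to $|z|^{-d-\alpha}dz$; see \cite{CZ,MZ}. In that case one jump leads from $x$ to any $y$, and the density is comparable to that of an equation with frozen coefficients.

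Much less is known for singular L\'evy measures. The basic example is the system $dx_t=\sigma(x_{t-})dZ_t$ of Bass and Chen \cite{BC1}, in which the components of $Z$ are independent stable processes. Here the local Harnack inequality fails \cite{BC2}. Two-sided estimates have been proved when all jumps are parallel to fixed axes \cite{KR,KKK}. For general $\sigma$ there are constructions of the density and regularity estimates for the semigroup \cite{KRS,CHZ,KKS}. L\'eandre \cite{Le}, Picard \cite{Pi} and Ishikawa \cite{Is} studied the order of $p_t(x,y)$ as $t\to0$ for a fixed pair $(x,y)$, and Watanabe \cite{Wa} studied the tails of stable densities with general spectral measures. To our knowledge, neither uniform matching bounds nor a sharp pointwise bound for $\nabla\log p_t$ was available for non-diagonal systems.

We prove both, for all non-degenerate spectral measures. In the simplest case the result reads
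\[
p_t(x,y)\asymp t^{-d/\alpha}\sum_{k=0}^{N}t^k\,\nu_t^{\otimes k}
\Big\{\,\big|\Phi_{z_k}\circ\dots\circ\Phi_{z_1}(x)-y\big|\le t^{1/\alpha}\Big\},
\qquad |\nabla_x\log p_t(x,y)|\le Ct^{-1/\alpha}.
\]
Here $\Phi_z$ is the effect of a jump $z$, and $\nu_t$ is the L\'evy measure flattened below the scale $t^{1/\alpha}$. The integer $N$ depends on a bound for $|x-y|$, but not on $t$. The geometry of the maps $\Phi_z$ cannot be removed from the answer: Example \ref{ex:caustic} shows that freezing the coefficients gives a wrong power of $t$.

As in \cite{Pi}, we condition on the jumps above the scale $t^{1/\alpha}$. The main new step is Lemma \ref{lem:delete}. It replaces any number of jumps of intermediate size by at most $d$ of them, through a volume-preserving change of their lengths. The replacement gains a factorial, so the remaining estimates may lose a constant factor at each jump. For this reason energy estimates suffice for the small jumps, and no integration by parts in the jump variable is needed. The choice of a basis of maximal volume in that lemma is the classical device of Auerbach, and the energy method is the usual one for integro-differential equations (cf.\ \cite{DGW}).

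Section \ref{sec:pre} contains the assumptions and notation, and Section \ref{sec:main} the results. They are proved in Section \ref{sec:proofs}, and Section \ref{sec:ex} gives examples.

\section{Preliminaries}\label{sec:pre}

We write $B(y,h)$ for a closed ball, $|E|$ for Lebesgue measure, and $\nabla$ for the gradient in $x\in\R^d$. The parameter is $\eps\in\R^l$. The symbol $\partial^\beta$ denotes a mixed derivative of order $|\beta|$ in $(\eps,x,y)$. The positive constants $C$ and $c$ may change from line to line. They never depend on $t,\eps,x,y$, or on the configurations of jumps introduced below.

Fix $\alpha\in(0,2)$ and a finite measure $\pi$ on $S^{m-1}$, and put
\[
\Lambda(E)=\int_{S^{m-1}}\int_{-1}^{1}\one_E(\rho\theta)\,d\rho\,\pi(d\theta).
\]

\begin{ass}\label{A1}
The L\'evy measure $\nu$ on $\R^m\setminus\{0\}$ has the following properties.
\begin{enumerate}
\item[(i)] On $\{|z|\le1\}$ we have $\nu(dz)=\kappa(z)|z|^{-1-\alpha}\Lambda(dz)$, where $\kappa$ is a Borel function bounded above and below by positive constants.
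\item[(ii)] The measure $\pi$ is not concentrated on a proper linear subspace.
\item[(iii)] $\nu(|z|>1)<\infty$.
\end{enumerate}
\end{ass}

\begin{rem}
All non-degenerate symmetric stable measures are included, together with their tempered and truncated versions. The function $\kappa$ need not be even or continuous. Independent components correspond to $\pi=\delta_{e_1}+\dots+\delta_{e_m}$.
\end{rem}

Let $d\mu$ be a Poisson random measure with intensity $ds\,\nu(dz)$, and let $d\overline\mu$ be the same measure compensated on $\{|z|\le1\}$. We consider
\begin{equation}\label{sde}
dx_s=a(\eps,x_s)\,ds+\int b_z(\eps,x_{s-})\,d\overline\mu,\qquad x_0=x.
\end{equation}

\begin{ass}\label{A2}
The $\R^d$-valued coefficients have the following properties.
\begin{enumerate}
\item[(i)] The function $a$ is smooth, and bounded together with all its derivatives.
\item[(ii)] On $\{|z|\le1\}$, the function $b$ is smooth in $(\eps,x,z)$, bounded together with all its derivatives, and $b_0=0$. On $\{|z|>1\}$ it is Borel in $z$ and smooth in $(\eps,x)$, and each derivative of positive order in $(\eps,x)$ is bounded uniformly in $z$.
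\item[(iii)] $\inf_{\eps,x,z}|\det(I+\nabla b_z(\eps,x))|>0$.
\end{enumerate}
\end{ass}

\begin{ass}\label{A3}
The matrix $\sigma(\eps,x)=\partial_zb_z(\eps,x)|_{z=0}$ satisfies $|\sigma(\eps,x)^*\xi|\ge c|\xi|$ for all $\eps$, $x$ and $\xi\in\R^d$.
\end{ass}

These assumptions are in force throughout, and we usually omit $\eps$. Equation \eqref{sde} has a unique solution \cite{IW}, whose semigroup is denoted by $P_t$. By Hadamard's theorem, $\Phi_z(x)=x+b_z(x)$ is a diffeomorphism of $\R^d$. The derivatives of positive order of $\Phi_z$ and $\Phi_z^{-1}$ are bounded uniformly in $z$.

Fix a terminal time $t\in(0,1]$, and define
\[
r=t^{1/\alpha},\qquad \nu_t(dz)=\Big(1\wedge\frac{|z|}{r}\Big)^{1+\alpha}\nu(dz),\qquad
a_t=a-\int_{|z|\le1}b_z\,\nu_t(dz).
\]
Thus $\nu_t=\kappa(z)(r\vee|z|)^{-1-\alpha}\Lambda$ on the unit ball. Let $\lambda_t$ be the total mass of $\nu_t$. Direct integration gives
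\begin{equation}\label{mass}
t\lambda_t\le C,\qquad t\,\nu_t(|z|>\sqrt r)\le Ct^{1/2},\qquad
t\|\partial^\beta a_t\|_\infty\le C_\beta\Big(t+r+t\int_r^1\rho^{-\alpha}d\rho\Big).
\end{equation}
The last expression is bounded and tends to $0$ with $t$.

Let $\Omega_n$ be the set of configurations $\omega=\{(s_1,z_1),\dots,(s_n,z_n)\}$ with $0<s_1<\dots<s_n<t$. We give it the measure $d\omega=\prod_i ds_i\,\nu_t(dz_i)$, of total mass $(t\lambda_t)^n/n!$. For $f\ge0$,
\begin{equation}\label{union}
\int_{\Omega_k}\int_{\Omega_j}f(\omega\cup\omega')\,d\omega'\,d\omega=\binom{k+j}{j}\int_{\Omega_{k+j}}f(\omega)\,d\omega .
\end{equation}
With $\varphi_s$ the flow of the vector field $a_t$, put
\[
F_\omega=\varphi_{t-s_n}\circ\Phi_{z_n}\circ\varphi_{s_n-s_{n-1}}\circ\dots\circ\Phi_{z_1}\circ\varphi_{s_1},
\qquad I_n(f)=\int_{\Omega_n}f(F_\omega(x))\,d\omega .
\]
For $n=0$ this means $I_0(f)=f(\varphi_t(x))$. The comparison function in our estimates is
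\begin{equation}\label{G}
G_t^N(x,y)=t^{-d/\alpha}\sum_{k=0}^N I_k\big(\one_{B(y,r)}\big).
\end{equation}
It measures the set of paths which follow the drift, make at most $N$ jumps, and end within distance $t^{1/\alpha}$ of $y$.

\section{Main theorems}\label{sec:main}

\begin{thm}\label{T1}
For small $t$, the law of $x_t$ has a positive density $p_t(x,y)$ which is smooth in $(\eps,x,y)$. For every $R>0$ there are an integer $N$ and constants $t_R,C>0$ such that
\[
C^{-1}G^N_t(x,y)\le p_t(x,y)\le C\,G^N_t(x,y)
\]
for all $t\le t_R$, all $\eps$, and all $x,y$ with $|x-y|\le R$. One can take $N\le C_0(1+R)$, with $C_0$ independent of $R$.
\end{thm}

\begin{thm}\label{T2}
For every $R>0$ and every $\beta\ne0$ there is $C$ such that, in the region of Theorem \ref{T1},
\[
\frac{|\partial^\beta p_t(x,y)|}{p_t(x,y)}+|\partial^\beta\log p_t(x,y)|\le C\,t^{-|\beta|/\alpha}.
\]
\end{thm}

The next statement has no restriction on the terminal point.

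\begin{thm}\label{T3}
Let $\partial^\beta$ act on $(\eps,x)$, and put $\Gamma^\beta_t=(\partial^\beta p_t/p_t)(x,x_t)$. For small $t$ and every bounded Borel function $f$,
\[
\partial^\beta\,\E[f(x_t)]=\E\big[f(x_t)\,\Gamma_t^\beta\big].
\]
For every $M>0$ there is $C$ such that, for all sufficiently small $t$, uniformly in $(\eps,x)$,
\[
\E\big[\,|\Gamma^\beta_t|\,;\,|\Gamma^\beta_t|>Ct^{-|\beta|/\alpha}\big]\le Ct^M .
\]
Consequently $|\partial^\beta P_tf|\le Ct^{-|\beta|/\alpha}P_t|f|+Ct^M\|f\|_\infty$.
\end{thm}

Call the equation \emph{balanced} if $t\|a_t\|_\infty\le Ct^{1/\alpha}$ for $t\le1$. This always holds for $\alpha>1$. It holds for $\alpha=1$ if $\kappa$ is even, and for $\alpha<1$ if $a=\int_{|z|\le1}b_z\,\nu(dz)$.

\begin{cor}\label{C}
Suppose that the equation is balanced, and let $R>0$. There are $N$ and $C$ such that, for all sufficiently small $t$ and $|x-y|\le R$,
\begin{gather}
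p_t(x,y)\asymp t^{-d/\alpha}\sum_{k=0}^Nt^k\,\nu_t^{\otimes k}\Big\{(z_1,\dots,z_k):\big|\Phi_{z_k}\circ\dots\circ\Phi_{z_1}(x)-y\big|\le t^{1/\alpha}\Big\},\label{simple}\\
|\partial_t\log p_t(x,y)|\le C/t.\label{time}
\end{gather}
Moreover, if $f\ge0$ vanishes outside $B(x,R)$, then
\[
C^{-1}P_tf(x)\le P_sf(x')\le C\,P_tf(x)\qquad\text{for } t/2\le s\le t,\quad |x'-x|\le t^{1/\alpha}.
\]
\end{cor}

Thus these solutions of the Cauchy problem satisfy a Harnack inequality without time lag, even for noises for which the local Harnack inequality is false.

\begin{rem}
By scaling, the order $t^{-|\beta|/\alpha}$ in the variables $x,y$ is optimal already for stable processes. The dependence of $N$ on $R$ is necessary: if the jumps are bounded, then $G^N_t$ vanishes at large distances, while $p_t$ does not.
\end{rem}

\begin{rem}
Assumption \ref{A2} (iii), which is also made in \cite{Ta}, cannot simply be dropped. Suppose that we add to a balanced equation a jump of positive rate which maps an open set to a point $y_0$. By \eqref{simple}, the density near $y_0$ is then at least a positive multiple of $\int_{|y-y_0|^\alpha}^{t/2}s^{-d/\alpha}ds$, which is unbounded if $d\ge\alpha$. We do not treat non-invertible jumps, a Brownian term, or degenerate $\sigma$.
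\end{rem}

\section{Proofs}\label{sec:proofs}

For $0\le u\le v\le t$, let $F_\omega^{u,v}$ be the map defined like $F_\omega$ on the time interval $(u,v]$, using the points of $\omega$ in that interval. Let $\Omega_n(u,v)$ be the set of configurations with all times in $(u,v)$. The chain rule and \eqref{mass} give the following fact.
\begin{equation}\label{chain}
\parbox{0.85\textwidth}{If $\omega$ has $n$ points, then the first and second derivatives of $F^{u,v}_\omega$ in $(\eps,x)$ and in the marks $z_i\in B(0,1)$, as well as the Lipschitz constant of $(F^{u,v}_\omega)^{-1}$, are at most $C^{n+1}$.}
\end{equation}
For an exponent $q>0$, to be chosen later, put
\[
W_y(w)=\big(1+|w-y|/r\big)^{-q}.
\]
We shall often use the inequality
\begin{equation}\label{slow}
W_y(w)\le\big(1+|w-w'|/r\big)^q\,W_y(w').
\end{equation}

\subsection{Inserting and deleting jumps}

Everything in this subsection remains true when $a_t$ is replaced by $0$.

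\begin{lem}\label{lem:insert}
For every $k\ge0$ there are $h_k>0$ and $C_k\ge1$, with $C_kh_k\le1$, which have the following property. Let $\omega\in\Omega_k(u,v)$, $0<h\le h_k$, and let $E\subset B(F_\omega^{u,v}(x),h)$ be a Borel set. For distinct times $s_1,\dots,s_d\in(u,v)$ not used by $\omega$,
\begin{equation}\label{ins1}
\Lambda^{\otimes d}\Big\{z:\ \max_i|z_i|\le C_kh,\ \ F^{u,v}_{\omega\cup\{(s_i,z_i)\}_{i\le d}}(x)\in E\Big\}\ge |E|/C_k .
\end{equation}
In particular, if $r\le h$, then
\begin{equation}\label{ins2}
\int_{\Omega_d(u,v)}\one_E\big(F^{u,v}_{\omega\cup\omega'}(x)\big)\,d\omega'\ge c_k\,(v-u)^d\,h^{-d(1+\alpha)}|E| .
\end{equation}
\end{lem}

\begin{proof}
The constants in this proof depend on $k$. Fix directions $\theta_1,\dots,\theta_d$, and let $H(\rho)$ be the endpoint obtained with $z_i=\rho_i\theta_i$. Since $\Phi_0$ is the identity, $H(0)=F^{u,v}_\omega(x)$ and $\partial_iH(0)=M_i\theta_i$, where
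\[
M_i=(\nabla F_\omega^{s_i,v})(w_i)\,\sigma(w_i),\qquad w_i=F^{u,s_i}_\omega(x).
\]
By \eqref{chain} and Assumption \ref{A3}, $\|M_i\|\le C$ and $|M_i^*\xi|\ge c|\xi|$. By Assumption \ref{A1} (ii), $\int|\xi\cdot M_i\theta|^2\pi(d\theta)\ge c$ for each unit vector $\xi$. Since the integrand is bounded, $\pi\{|\xi\cdot M_i\theta|\ge c'\}\ge c'$.

Apply this successively, with $\xi$ orthogonal to $M_1\theta_1,\dots,M_{i-1}\theta_{i-1}$. We find that $|\det\nabla H(0)|\ge c$ on a set of directions of $\pi^{\otimes d}$-measure at least $c$. For these directions, \eqref{chain} and the inverse function theorem show that $H$ maps $\{|\rho|\le Ch\}$ onto a set containing $B(H(0),h)$, for all $h$ below a positive constant. The Jacobian of $H$ is bounded, so $\{|\rho|\le Ch:H(\rho)\in E\}$ has measure at least $c|E|$. This proves \eqref{ins1}. If $r\le h$, then $\nu_t\ge ch^{-1-\alpha}\Lambda$ on $B(0,C_kh)$, and \eqref{ins2} follows.
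\end{proof}

\begin{lem}\label{lem:double}
Let $q>d(1+\alpha)$, $k\ge0$ and $r\le h_k/2$. Then
\[
I_k\big(W_y\one_{B(y,h_k/4)}\big)\le C_{k,q}\,I_{k+d}\big(\one_{B(y,r)}\big).
\]
\end{lem}

\begin{proof}
Let $r\le h\le h_k/2$. If $F_\omega(x)\in B(y,h)$, then $B(y,r)\subset B(F_\omega(x),2h)$. By \eqref{ins2}, \eqref{union} and $t=r^\alpha$,
\[
I_k\big(\one_{B(y,h)}\big)\le C\,(h/r)^{d(1+\alpha)}\,I_{k+d}\big(\one_{B(y,r)}\big).
\]
Multiply by $(h/r)^{-q}$ and sum over $h=2^ir\le h_k/2$, $i\ge0$.
\end{proof}

\begin{lem}\label{lem:access}
Let $R>0$ and $J=\lceil4R/h_0\rceil$. For small $t$ and $|x-y|\le R$, we have $G_t^{Jd}(x,y)\ge c_R\,t^{Jd}$.
\end{lem}

\begin{proof}
Take $t$ so small that $r\le h_0/4$ and $t\|a_t\|_\infty\le h_0/4$. Put $y_i=x+i(y-x)/J$, and divide $(0,t)$ into $J$ equal intervals. If $w\in B(y_{i-1},h_0/4)$, then $B(y_i,h_0/4)\subset B(\varphi_{t/J}(w),h_0)$. By \eqref{ins2} with $k=0$ and $h=h_0$, the configurations of $d$ jumps in the $i$-th interval which carry $w$ into $B(y_i,h_0/4)$ have measure at least $c\,t^d$. In the last interval we use the target $B(y,r)$ instead, and get $c\,t^dr^d$. Multiplying these bounds proves the lemma.
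\end{proof}

The next lemma shows that boundedly many jumps suffice, even if each jump is given an extra weight $D$.

\begin{lem}\label{lem:delete}
Let $D\ge1$, $q>0$, and let $L$ be a positive integer. There are a constant $C$ and, for each $(t,\eps,x)$, a measure $\mathfrak m$ on $\R^d$ of total mass at most $Ct^{L/2}$, such that for all $y$,
\[
\sum_{n=0}^\infty D^nI_n(W_y)\le C\sum_{k=0}^{L+d}I_k(W_y)+\int W_y\,d\mathfrak m .
\]
\end{lem}

\begin{proof}
Call a jump \emph{long} if $|z|>\sqrt r$, and \emph{short} otherwise. By \eqref{mass}, the configurations with $k$ long and $j$ short jumps have measure at most
\[
\frac{(Ct^{1/2})^k}{k!}\,\frac{C^j}{j!}.
\]
Hence the configurations with $k>L$ or $j>r^{-1/2}$, weighted by $D^{k+j}$, have total measure at most $Ct^{L/2}$. Let $\mathfrak m$ be the image of this weighted measure under $\omega\mapsto F_\omega(x)$.

Now fix a configuration $\eta$ of $k\le L$ long jumps, and fix $1\le j\le r^{-1/2}$. We label the short jumps $(s_i,\rho_i\theta_i)$, $1\le i\le j$, in arbitrary order. They are then integrated against
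\[
\frac1{j!}\prod_{i=1}^j g(\theta_i,\rho_i)\,d\rho_i\,\pi(d\theta_i)\,ds_i,\qquad
g(\theta,\rho)=\kappa(\rho\theta)\,(r\vee|\rho|)^{-1-\alpha},
\]
over $|\rho_i|\le\sqrt r$. Fix also the times $s_i$ and the directions $\theta_i$, and let $H(\rho)$ be the endpoint of the path. By Taylor's formula and \eqref{chain},
\begin{equation}\label{taylor}
\Big|H(\rho)-F_\eta(x)-\sum_{i=1}^j\rho_iv_i\Big|\le C^{j}|\rho|^2\qquad(\rho\in[-1,1]^j),
\end{equation}
where the vectors $v_i=\partial_iH(0)$ do not depend on $\rho$.

Let $V$ be the span of the $v_i$. Consider a set $S\subset\{1,\dots,j\}$ such that $(v_i)_{i\in S}$ is a basis of $V$; then $\#S\le d$. For $h\notin S$ write $v_h=\sum_{i\in S}c_{hi}v_i$, and define
\[
\rho_i'=\rho_i+\sum_{h\notin S}c_{hi}\rho_h\quad(i\in S),\qquad\rho'_h=0\quad(h\notin S).
\]
Then $\sum_i\rho'_iv_i=\sum_i\rho_iv_i$. Let $U_S$ be the set of $\rho\in[-\sqrt r,\sqrt r]^j$, with all coordinates non-zero, for which $(\rho_iv_i)_{i\in S}$ spans the largest volume among all choices of $S$. The sets $U_S$ cover the cube up to a null set. (If $V=\{0\}$, the only choice is $S=\emptyset$.)

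On $U_S$, replacing $\rho_iv_i$ by $\rho_hv_h$ multiplies the volume by $|c_{hi}\rho_h/\rho_i|$. Therefore $|c_{hi}\rho_h|\le|\rho_i|$, and
\[
|\rho_i'|\le j|\rho_i|\le j\sqrt r\le1\qquad(i\in S).
\]
This has two consequences. First, $g(\theta_i,\rho_i)\le Cj^{1+\alpha}g(\theta_i,\rho_i')$ for $i\in S$. Second, \eqref{taylor} gives $|H(\rho)-H(\rho')|\le C^jr$, so that by \eqref{slow},
\[
W_y(H(\rho))\le C^j\,W_y(H(\rho')).
\]

A jump of length zero has no effect. Hence $H(\rho')=F_{\eta\cup\omega'}(x)$, where $\omega'=\{(s_i,\rho_i'\theta_i)\}_{i\in S}$. For fixed $(\rho_h)_{h\notin S}$, the map $(\rho_i)_{i\in S}\mapsto(\rho'_i)_{i\in S}$ is a translation. Make this change of variables, and then drop all constraints except $|\rho'_i|\le1$. The integrand $W_y(F_{\eta\cup\omega'}(x))$ does not depend on the jumps with index outside $S$, and each of them contributes at most the factor $t\lambda_t\le C$. There are at most $2^j$ sets $S$. Thus the integral of $W_y(H)$ over all configurations of $j$ short jumps is at most
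\[
\frac{C^{j}}{j!}\sum_{e=0}^d\int_{\Omega_e}W_y\big(F_{\eta\cup\omega'}(x)\big)\,d\omega' .
\]
This bound is trivial for $j=0$. Multiply by $D^{k+j}$, sum over $j$, integrate over $\eta$ using \eqref{union}, and sum over $k\le L$.
\end{proof}

\subsection{The small jumps}

By thinning, split $d\mu$ into independent Poisson random measures with L\'evy measures $\nu_t$ and $\nu-\nu_t$. Let $Q_s$ be the semigroup of the equation with drift $a_t$, driven by the second measure, compensated. Put $T_zf=f\circ\Phi_z$. Conditioning on the first measure gives
\begin{equation}\label{interlace}
P_t=e^{-t\lambda_t}\sum_{n=0}^\infty\int_{\Omega_n}P_\omega\,d\omega,\qquad
P_\omega=Q_{s_1}T_{z_1}Q_{s_2-s_1}\cdots T_{z_n}Q_{t-s_n}.
\end{equation}
The Markov kernels $P^{u,v}_\omega$ are defined in the same way on $(u,v]$.

In the next lemma, and in the proof of the one after it, we measure $x,y,z,\eps$ in units of $r$ and time in units of $t$. The generator of $Q_s$ then becomes
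\[
\cL f=\hat a\cdot\nabla f+\int\big(\Delta_zf-\hat b_z\cdot\nabla f\big)\,\nu^0(dz),\qquad
\Delta_zf=f\circ(\mathrm{id}+\hat b_z)-f,
\]
where
\begin{gather*}
\hat a(\eps,x)=\frac tr\,a_t(r\eps,rx),\qquad \hat b_z(\eps,x)=\frac1r\,b_{rz}(r\eps,rx),\\
\nu^0(dz)=\kappa(rz)\big(1-|z|^{1+\alpha}\big)|z|^{-1-\alpha}\Lambda(dz).
\end{gather*}
For each $t$ the field $\hat a$ is bounded, and its derivatives of positive order are bounded uniformly in $t$. Also $|\partial^\beta\hat b_z|\le C_\beta r^{|\beta|}|z|$. From now on $t$ is so small that $|\nabla\hat b_z|\le1/4$ for $|z|\le1$. Write $\|\cdot\|_k$ for the norm of the Sobolev space $H^k(\R^d)$, and $H^\infty=\bigcap_kH^k$.

\begin{lem}\label{lem:sobolev}
For every integer $k\ge0$ there are $C$ and $K$ such that, for $0<s\le1$,
\[
\|Q_s\|_{H^{k}\to H^{k}}+\|Q_s\|_{H^{-k}\to H^{-k}}\le C,\qquad\|Q_s\|_{H^{-k}\to H^k}\le Cs^{-K}.
\]
Moreover, $\int Q_sf\,dx\ge c\int f\,dx$ for $0\le f\in H^\infty$.
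\end{lem}

\begin{proof}
We treat $\cL$ and its formal adjoint together, by considering operators
\begin{equation}\label{class}
\cM f=\hat a\cdot\nabla f+\hat cf+\int\big(\Delta_zf-\hat b_z\cdot\nabla f+\gamma_z\Delta_zf\big)\,\nu^0(dz).
\end{equation}
Here $\hat a$ is as above, $|\nabla\hat b_z|\le1/2$, and the functions $\hat c$, $\hat b_z/|z|$, $\gamma_z/|z|$ are uniformly bounded together with all their derivatives.

The adjoint $\cL^*$ is of this form. Indeed, write $(\mathrm{id}+\hat b_z)^{-1}=\mathrm{id}+b'_z$, and let $1+\gamma_z$ be the Jacobian of this map. The functions $\hat b_z+b'_z$ and $\gamma_z+\operatorname{div}\hat b_z$ are $O(|z|^2)$ together with all their derivatives. The operator $\cL^*$ is \eqref{class} with jump coefficient $b'_z$, drift $-\hat a+\int(\hat b_z+b'_z)\nu^0(dz)$, and $\hat c=-\operatorname{div}\hat a+\int(\gamma_z+\operatorname{div}\hat b_z)\nu^0(dz)$.

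\emph{Step 1: the energy inequality.} Put $\cE(f)=\int\|\Delta_zf\|_0^2\,\nu^0(dz)$. For real $f\in H^\infty$,
\[
\big\langle\Delta_zf-\hat b_z\cdot\nabla f,\,f\big\rangle
=-\tfrac12\|\Delta_zf\|_0^2+\tfrac12\int f^2\Big(\det\nabla(\mathrm{id}+\hat b_z)^{-1}-1+\operatorname{div}\hat b_z\Big)dx,
\]
and the last bracket is $O(|z|^2)$. Also $|\langle\hat a\cdot\nabla f,f\rangle|\le C\|f\|_0^2$.

Next we commute with a derivative $\nabla^\beta$ in $x$, with $|\beta|\le k$. The chain rule gives
\[
\nabla^\beta\big(f\circ(\mathrm{id}+\hat b_z)\big)=\Big(\nabla^\beta f\Big)\circ(\mathrm{id}+\hat b_z)+\sum_{|\beta'|\le k}g_{\beta'}\,\Big(\nabla^{\beta'}f\Big)\circ(\mathrm{id}+\hat b_z),
\]
where each $g_{\beta'}$ is a polynomial without constant term in the derivatives of $\hat b_z$. If $g^1_{\beta'}$ denotes its linear part, then $\nabla^\beta(\hat b_z\cdot\nabla f)=\hat b_z\cdot\nabla\nabla^\beta f+\sum g^1_{\beta'}\nabla^{\beta'}f$. Hence
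\[
\big[\nabla^\beta,\ \Delta_z-\hat b_z\cdot\nabla\big]f=\sum_{|\beta'|\le k}\Big(g_{\beta'}\,\Delta_z\nabla^{\beta'}f+(g_{\beta'}-g^1_{\beta'})\nabla^{\beta'}f\Big).
\]
The $L^2$ norm of this expression is at most $C|z|\sum_{\beta'}\|\Delta_z\nabla^{\beta'}f\|_0+C|z|^2\|f\|_k$. The same bound holds for $\nabla^\beta(\gamma_z\Delta_zf)$. The commutator with $\hat a\cdot\nabla+\hat c$ is bounded by $C\|f\|_k$. Since $\int|z|^2\nu^0(dz)\le C$, the Cauchy--Schwarz and Young inequalities give
\begin{equation}\label{energy}
\sum_{|\beta|\le k}\big\langle\nabla^\beta\cM f,\nabla^\beta f\big\rangle\le-\frac14\sum_{|\beta|\le k}\cE(\nabla^\beta f)+C_k\|f\|_k^2 .
\end{equation}

\emph{Step 2: the semigroup.} Let $\cM^\delta$ be obtained by restricting $\nu^0$ to $\{|z|>\delta\}$. It is a bounded perturbation of a transport operator, so it generates a semigroup on each $H^k$. Inequality \eqref{energy} holds for $\cM^\delta$ and the truncated form, so these semigroups are bounded for $s\le1$, uniformly in $\delta$. Taylor's formula gives $\|(\cM-\cM^\delta)f\|_k\le C\delta^{2-\alpha}\|f\|_{k+2}$.

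By Duhamel's formula, the semigroups converge on $H^\infty$ as $\delta\to0$. The limit $S_s$ is bounded on each $H^k$, and $\partial_sS_sf=\cM S_sf$ in $H^\infty$. If $\cM=\cL$, It\^o's formula gives $S_s=Q_s$. If $\cM=\cL^*$, then $\langle Q_{s-u}f,S_ug\rangle$ is constant in $u$, so $S_s=Q_s^*$. This proves the first estimate.

\emph{Step 3: coercivity.} We claim that
\begin{equation}\label{garding}
\|f\|_{\alpha/2}^2\le C\big(\cE(f)+\|f\|_0^2\big).
\end{equation}
By a change of variables, the forms $\cE$ of $\cL$ and $\cL^*$ are comparable, so it suffices to treat $\cL$. We use \eqref{ins1} with $k=0$ and zero drift, which is invariant under our change of units. Put $\Psi_z=\mathrm{id}+\hat b_z$ and $h_*=h_0/2$, and let $\Lambda_h$ be the restriction of $\Lambda$ to $B(0,C_0h)$. For $h\le h_*$,
\begin{align*}
\iint_{|x-w|\le h}|f(x)-f(w)|^2\,dw\,dx
&\le C\int\big\|f\circ\Psi_{z_d}\circ\dots\circ\Psi_{z_1}-f\big\|_0^2\,\Lambda_h^{\otimes d}(dz)\\
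&\le Ch^{d-1}\int\|\Delta_zf\|_0^2\,\Lambda_h(dz).
\end{align*}
The second line follows by telescoping, since the Jacobians are bounded below. Multiply by $h^{-d-1-\alpha}$ and integrate over $(0,h_*)$. As $C_0h_*\le1/2$, this gives
\[
\iint_{|x-w|\le h_*/2}\frac{|f(x)-f(w)|^2}{|x-w|^{d+\alpha}}\,dw\,dx
\le C\int_{|z|\le1/2}\|\Delta_zf\|_0^2\,\frac{\Lambda(dz)}{|z|^{1+\alpha}}\le C\cE(f),
\]
and \eqref{garding} follows.

\emph{Step 4: smoothing.} By \eqref{energy} and \eqref{garding},
\[
\sup_{s\le1}\|S_sf\|_k^2+\int_0^1\|S_sf\|^2_{k+\alpha/2}\,ds\le C\|f\|_k^2
\]
for integers $k\ge0$. By interpolation this holds for all real $k\ge0$. Therefore
\[
s\,\|S_sf\|^2_{k+\alpha/2}\le C\int_0^s\|S_uf\|^2_{k+\alpha/2}\,du\le C\|f\|^2_k .
\]
Iterating, we see that $Q_s$ and $Q_s^*$ map $H^0$ into $H^k$ with norm at most a constant times a negative power of $s$. Duality and $Q_s=Q_{s/2}Q_{s/2}$ give the second estimate.

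\emph{Step 5: the mass.} Let $\chi_n(x)=(1+|x/n|^2)^{-d}$. The expression \eqref{class} for $\cL^*$ shows that $\cL^*\chi_n\ge-(C+o(1))\chi_n$ as $n\to\infty$, for fixed $t$. Hence $\langle Q_sf,\chi_n\rangle\ge e^{-C-o(1)}\langle f,\chi_n\rangle$ for $f\ge0$. Let $n\to\infty$.
\end{proof}

The following statement is in the original units.

\begin{lem}\label{lem:kernel}
Let $0\le u<v\le t$ and $\omega\in\Omega_n(u,v)$. The kernel $P^{u,v}_\omega$ has a density $p^{u,v}_\omega(x,y)$, smooth in $(\eps,x,y)$. For every $\beta$ and $q$ there are $C$ and $K$, independent of $n$, such that
\begin{gather}
|\partial^\beta p^{u,v}_\omega(x,y)|\le C^{n+1}\Big(\frac t{v-u}\Big)^{K}r^{-d-|\beta|}\,W_y\big(F^{u,v}_\omega(x)\big),\label{k1}\\
\int|y-F^{u,v}_\omega(x)|^2\,P^{u,v}_\omega(x,dy)\le C^{n+1}r^2\,\frac{v-u}t,\label{k2}\\
\int p^{u,v}_\omega(x,y)\,dx\ge C^{-n-1}.\label{k3}
\end{gather}
The same holds if the last point of $\omega$ is at time $v$.
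\end{lem}

\begin{proof}
We work in the new units, put $\tau=v-u\le1$, and omit the superscripts.

\emph{Uniform bounds.} The operators $T_z$ are uniformly bounded on $H^k$ for each $k\in\mathbb Z$, by the chain rule and duality. One of the $n+1$ factors $Q$ in $P_\omega$ has duration at least $\tau/(n+1)$. So Lemma \ref{lem:sobolev} gives
\begin{equation}\label{opnorm}
\|P_\omega\|_{H^{-k}\to H^k}\le C^{n+1}\tau^{-K}.
\end{equation}

The same bound holds for the derivatives in $\eps$. To see this, note that each $\eps$-derivative of $T_z$ or $\cL$ is an operator which loses a fixed number of derivatives on the scale $H^k$, $k\in\mathbb Z$, with norm bounded uniformly in $t$ and $z$. For $\cL$ this follows from
\[
\partial_\eps\cL f=\partial_\eps\hat a\cdot\nabla f+\int\partial_\eps\hat b_z\cdot\Delta_z\nabla f\,\nu^0(dz),\qquad
\|\Delta_zg\|_k\le C|z|\,\|g\|_{k+1},
\]
and from further differentiation of this formula. Duhamel's formula gives $\partial_\eps Q_s=\int_0^sQ_{s-s'}(\partial_\eps\cL)Q_{s'}\,ds'$. Thus an $\eps$-derivative of $P_\omega$ of order $j$ is a sum of at most $C^{n+1}$ products, each integrated over at most $j$ intermediate times. Each product contains at most $j$ differentiated factors, and at most $n+j+1$ factors $Q$, of total duration $\tau$. The longest factor $Q$ regains all the lost derivatives. The same argument bounds the remainders of the difference quotients, which justifies the differentiation.

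The Dirac mass $\delta_y$ is a $C^j$ function of $y$ with values in $H^{-k}$ when $k>j+d/2$. Hence $p_\omega(x,y)=\langle\delta_x,P_\omega\delta_y\rangle$ is a smooth density of $P_\omega$, and
\begin{equation}\label{sup}
\|\partial^\beta p_\omega\|_\infty\le C^{n+1}\tau^{-K}.
\end{equation}

\emph{Moments.} Let $\xi_s$ be the process with semigroup $Q_s$ started at $w$. Gronwall's inequality gives
\[
|\xi_s-\varphi_s(w')|\le C\Big(|w-w'|+\sup_{s'\le s}|Y_{s'}|\Big),
\]
where $Y$ is a martingale with bounded jumps and predictable quadratic variation at most $Cs$. Each jump $\Phi_z$ multiplies distances by at most $C$. The Burkholder and Doob inequalities, applied on each interval between jumps, give \eqref{k2} and
\begin{equation}\label{mom}
\int\big(1+|y-F_\omega(x)|\big)^{2q}p_\omega(x,y)\,dy\le C^{n+1}.
\end{equation}

\emph{Interpolation.} Let $U$ be the unit ball of $\R^{l+2d}$ centred at $(\eps,x,y)$. By \eqref{mom} and \eqref{chain},
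\[
\|p_\omega\|_{L^1(U)}\le C^{n+1}\big(1+|y-F_\omega(x)|\big)^{-2q}.
\]
The Gagliardo--Nirenberg inequality gives $\|g\|_{C^j(U)}\le C\|g\|_{L^1(U)}^{1/2}\|g\|_{C^{j'}(U)}^{1/2}$ with $j'=2j+l+2d$. Together with \eqref{sup}, this proves \eqref{k1}.

Finally, Lemma \ref{lem:sobolev} and Assumption \ref{A2} give $\int P_\omega f\,dx\ge C^{-n-1}\int f\,dx$ for non-negative test functions $f$. This is \eqref{k3} for almost every $y$. It holds for every $y$, because the left side is continuous by \eqref{k1}.
\end{proof}

\subsection{Proofs of Theorems \ref{T1} and \ref{T2}}

By \eqref{interlace} and \eqref{k1}, the series
\begin{equation}\label{series}
p_t(x,y)=e^{-t\lambda_t}\sum_{n=0}^\infty\int_{\Omega_n}p_\omega(x,y)\,d\omega
\end{equation}
converges with all its derivatives and defines a smooth density of $x_t$. For every $\beta$ and $q$ there is $D$ such that
\begin{equation}\label{upper0}
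|\partial^\beta p_t(x,y)|\le D\,r^{-d-|\beta|}\sum_{n=0}^\infty D^nI_n(W_y).
\end{equation}

\begin{lem}\label{lem:upper}
Let $M>0$, $L=\lceil2M+2d/\alpha\rceil$ and $N=L+2d$. For all $t$ below a threshold depending on $M$, and for every $\beta$,
\[
|\partial^\beta p_t(x,y)|\le C\,r^{-|\beta|}\big(G^N_t(x,y)+e_t(x,y)\big),
\]
where $e_t\ge0$ and $\sup_ye_t(x,y)+\int e_t(x,y)\,dy\le Ct^M$.
\end{lem}

\begin{proof}
Choose $q>d(1+\alpha)$ with $q\ge d+\alpha M$. Apply Lemma \ref{lem:delete} to \eqref{upper0}, and then Lemma \ref{lem:double} for $k\le L+d$. This gives the inequality with
\[
e_t(x,y)=r^{-d}\int W_y\,d\mathfrak m+r^{-d}\sum_{k=0}^{L+d}I_k\big(W_y\one_{B(y,h_k/4)^c}\big).
\]
The supremum and the integral in $y$ of the first term are at most $Cr^{-d}t^{L/2}$. Those of the second term are at most $Cr^{q-d}$. Both quantities are at most $Ct^M$.
\end{proof}

\begin{lem}\label{lem:lower}
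For every $k\ge0$ there are $c_k,t_k>0$ such that, for $t\le t_k$ and all $x,y$,
\[
p_t(x,y)\ge c_k\,r^{-d}I_k\big(\one_{B(y,r)}\big).
\]
\end{lem}

\begin{proof}
Fix $\omega\in\Omega_k$ with $|F_\omega(x)-y|\le r$. We insert $d$ jumps in a short interval, in order to reach a ball from which the density of arriving at $y$ is large.

Let $u$ be the left endpoint of the first longest gap between the times $0,s_1,\dots,s_k,t$. Put $v=u+\delta t$, where $\delta\le1/(2k+2)$ will be chosen below. Then $\omega$ has no point in $(u,v]$, and $t-v\ge t/(2k+2)$. The constants below depend on $k$, but not on $\delta$.

Put $g(w)=p^{v,t}_\omega(w,y)$ and $w_0=(F_\omega^{v,t})^{-1}(y)$. By \eqref{k1}, \eqref{k3} and \eqref{chain},
\[
g(w)\le Cr^{-d}\big(1+|w-w_0|/r\big)^{-d-1},\qquad|\nabla g|\le Cr^{-d-1},\qquad\int g\,dw\ge c.
\]
The first and third bounds give a point $w_*\in B(w_0,Cr)$ with $g(w_*)\ge cr^{-d}$. By the second bound, there is $c_*\in(0,1)$ such that
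\begin{equation}\label{bump}
g\ge c_*r^{-d}\quad\text{on }B(w_*,2c_*r).
\end{equation}

By \eqref{k2}, the measure $P^{0,u}_\omega(x,\cdot)$ gives mass at least $1/2$ to a ball $U=B(F^{0,u}_\omega(x),Cr)$. By \eqref{chain} and the choice of $\omega$, we have $|F^{0,v}_\omega(x)-w_0|\le Cr$. Hence, for $w\in U$,
\[
B(w_*,c_*r)\subset B\big(\varphi_{v-u}(w),C_*r\big)
\]
with a constant $C_*\ge1$. Take $t$ so small that $C_*r\le h_0$. By \eqref{ins2}, the set of $\omega'\in\Omega_d(u,v)$ with $F^{u,v}_{\omega'}(w)\in B(w_*,c_*r)$ has measure at least $c\,\delta^d$. For these $\omega'$, \eqref{k2} and Chebyshev's inequality give
\[
P^{u,v}_{\omega'}\big(w,B(w_*,2c_*r)\big)\ge1-C\delta/c_*^2 .
\]
Now fix $\delta$ so that the right side is at least $1/2$. We have
\[
p_{\omega\cup\omega'}(x,y)=\iint P^{0,u}_\omega(x,dw)\,P^{u,v}_{\omega'}(w,dw')\,g(w').
\]
Together with \eqref{bump}, this gives $\int_{\Omega_d}p_{\omega\cup\omega'}(x,y)\,d\omega'\ge c_kr^{-d}$. Integrate over $\omega$, and use \eqref{union}, \eqref{series} and $t\lambda_t\le C$.
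\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Given $R$, take $J$ from Lemma \ref{lem:access}. Put $M=Jd+1$, and take $N$ from Lemma \ref{lem:upper}. Then $Jd\le N\le C_0(1+R)$, for a constant $C_0$ independent of $R$. For small $t$ and $|x-y|\le R$, Lemmas \ref{lem:access} and \ref{lem:lower} give
\begin{equation}\label{polylow}
c\,t^{Jd}\le G^N_t(x,y)\le C\,p_t(x,y).
\end{equation}
Hence $e_t\le CG_t^N$ in this region, and Lemma \ref{lem:upper} yields
\[
|\partial^\beta p_t(x,y)|\le Cr^{-|\beta|}G^N_t(x,y)\le Cr^{-|\beta|}p_t(x,y).
\]
The case $\beta=0$ is the two-sided estimate. The derivative $\partial^\beta\log p_t$ is a linear combination of products of ratios $\partial^{\beta'}p_t/p_t$ whose orders add up to $|\beta|$. This proves Theorem \ref{T2}. Finally, \eqref{polylow} with $R=1$ and the Chapman--Kolmogorov equation show that $p_t>0$ everywhere.
\end{proof}

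\subsection{Proofs of Theorem \ref{T3} and Corollary \ref{C}}

\begin{proof}[Proof of Theorem \ref{T3}]
By \eqref{chain} and \eqref{slow}, the bound \eqref{upper0} remains true, with a larger $D$, if its left side is replaced by the supremum over a ball of radius $r$ around $(\eps,x)$. For $q>d$ its right side is integrable in $y$. We may therefore differentiate $\int f(y)p_t(x,y)\,dy$ under the integral sign, which gives the formula.

Apply Lemma \ref{lem:upper} with $M+|\beta|/\alpha$ in place of $M$. With Lemma \ref{lem:lower}, it gives $|\partial^\beta p_t|\le C'r^{-|\beta|}(p_t+e_t)$. On the set where $|\partial^\beta p_t|>2C'r^{-|\beta|}p_t$ we have $p_t<e_t$, and so $|\partial^\beta p_t|\le2C'r^{-|\beta|}e_t$. Integration in $y$ proves the bound on the tail of $\Gamma^\beta_t$. The last assertion follows by splitting the expectation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
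Keep $J,M,L,N,q$ as in the proof of Theorem \ref{T1} and Lemma \ref{lem:upper}. Let $\tilde I_k$ be defined like $I_k$ with zero drift, that is,
\[
\tilde I_k(f)=\frac{t^k}{k!}\int f\big(\Phi_{z_k}\circ\dots\circ\Phi_{z_1}(x)\big)\,\nu_t^{\otimes k}(dz).
\]
Since the equation is balanced, removing the drift moves $F_\omega(x)$ by at most $C^{k+1}r$. By \eqref{slow}, $\tilde I_k(W_y)\asymp I_k(W_y)$ for each fixed $k$. Thus \eqref{upper0} and Lemma \ref{lem:delete} give, for all $x,y$,
\begin{equation}\label{b1}
p_t(x,y)\le Cr^{-d}\sum_{k=0}^{L+d}\tilde I_k(W_y)+Ct^M .
\end{equation}
For each fixed $k$, small $t$ and $|x-y|\le R$, Lemmas \ref{lem:double} and \ref{lem:lower} and \eqref{polylow} give
\begin{equation}\label{b2}
r^{-d}\tilde I_k(W_y)\le C\,p_t(x,y)+Cr^{q-d}\le C\,p_t(x,y).
\end{equation}
This implies the lower bound in \eqref{simple}. For the upper bound, apply Lemma \ref{lem:double} with zero drift to \eqref{b1}. The resulting error $Ct^M$ is at most $p_t/2$ for small $t$, by \eqref{polylow}.

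For $s<t$ we have $p_t(\cdot,y)=P_{t-s}p_s(\cdot,y)$, and $p_s(\cdot,y)$ is bounded with all its derivatives. It\^o's formula gives the backward equation
\begin{align*}
\partial_tp_t(x,y)={}&a_t\cdot\nabla p_t+\int\big(p_t(\Phi_z(x),y)-p_t-b_z\cdot\nabla p_t\big)\,(\nu-\nu_t)(dz)\\
&+\int p_t(\Phi_z(x),y)\,\nu_t(dz)-\lambda_tp_t .
\end{align*}
The first and last terms are at most $Cp_t/t$ in absolute value. By Theorem \ref{T2} with $R+1$, we have $|\nabla^2p_t(\cdot,y)|\le Cr^{-2}p_t(x,y)$ on $B(x,Cr)$. Since $\int|z|^2(\nu-\nu_t)(dz)\le Cr^2/t$, the second term obeys the same bound. For the third term, apply \eqref{b1} at the starting point $\Phi_z(x)$. Integration against $t\,\nu_t(dz)$ turns $\tilde I_k$ at $\Phi_z(x)$ into $(k+1)\tilde I_{k+1}$ at $x$. So \eqref{b2} and \eqref{polylow} bound this term by $Cp_t/t$ as well. This proves \eqref{time}.

Integrating \eqref{time} and the gradient bound, with $R+1$ in place of $R$, gives $p_s(x',y)\asymp p_t(x,y)$ for $y\in B(x,R)$. The Harnack inequality follows on integrating against $f$.
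\end{proof}

\section{Examples}\label{sec:ex}

\begin{exa}[systems with independent noises]
Let $Z^1,\dots,Z^d$ be independent symmetric $\alpha$-stable processes with the jumps larger than $\delta$ removed. Let $\sigma$ be a smooth matrix function, bounded together with its derivatives and its inverse. The It\^o system
\[
dx_s=a(x_s)\,ds+\sigma(x_{s-})\,dZ_s
\]
satisfies our assumptions, after rescaling $z$, provided that $\delta\sup_x\sup_{|\theta|=1}\|\nabla(\sigma(x)\theta)\|<1$. For the Marcus system, $\Phi_z$ is the time-one flow of the vector field $\sigma(\cdot)z$, and every finite $\delta$ is allowed. In both cases \eqref{G} is a finite sum of ordinary integrals over the times and lengths of the jumps, one integral for each sequence of axes. If $a=0$, the equations are balanced and \eqref{simple} applies.
\end{exa}

\begin{exa}[a caustic]\label{ex:caustic}
Take $d=2$ and $\delta=1$, and consider
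\[
dx^1_s=dZ^1_s,\qquad dx^2_s=x^1_{s-}\,dZ^1_s+dZ^2_s,\qquad x_0=0 .
\]
Fix $0<u<1/2$ and $y=(2u,u^2)$. The process with coefficients frozen at the origin has density of order $t^2$ at $y$. We show that, as $t\to0$,
\[
p_t(0,y)\asymp t^{\,2-\frac1{2\alpha}} .
\]
In particular, the density at $y$ tends to infinity if $\alpha<1/4$, although $y$ cannot be reached by a single jump.

The area-preserving map $(x^1,x^2)\mapsto(x^1,x^2-(x^1)^2/2)$ turns the system into a balanced equation with $b_z=(z_1,z_2-z_1^2/2)$. It sends $y$ to $y'=(2u,-u^2)$. Two jumps of $Z^1$, of lengths $\rho$ and $\rho'$, lead to
\[
\Big(\rho+\rho',\ -\tfrac14(\rho+\rho')^2-\tfrac14(\rho-\rho')^2\Big).
\]
This point lies in $B(y',r)$ if $|\rho+\rho'-2u|\le cr$ and $|\rho-\rho'|\le c\sqrt r$. These conditions define a set of area $cr^{3/2}$, so the term $k=2$ of \eqref{simple} is at least $c\,t^2r^{-1/2}$.

Conversely, $y'$ is at positive distance from the set of points reachable by one jump. Hence, for small $t$, a path with at most $N$ jumps which ends in $B(y',r)$ contains a jump of $Z^1$ and a second jump, both of length at least $c$. The measure $\nu_t$ has bounded density on such lengths. When all other jumps are fixed, the admissible pairs of lengths have area at most $Cr^{3/2}$ if both jumps belong to $Z^1$, and at most $Cr^2$ otherwise. Each of the other jumps contributes at most the factor $t\lambda_t\le C$. So every term of \eqref{simple} is at most $Ct^2r^{-1/2}$.
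\end{exa}

\begin{thebibliography}{99}\small
\bibitem{Ar} D.~G. Aronson, Bounds for the fundamental solution of a parabolic equation, \emph{Bull. Amer. Math. Soc.} 73 (1967).
\bibitem{BC1} R.~F. Bass and Z.-Q. Chen, Systems of equations driven by stable processes, \emph{Probab. Theory Related Fields} 134 (2006).
\bibitem{BC2} R.~F. Bass and Z.-Q. Chen, Regularity of harmonic functions for a class of singular stable-like processes, \emph{Math. Z.} 266 (2010).
\bibitem{Bi1} J.-M. Bismut, Calcul des variations stochastique et processus de sauts, \emph{Z. Wahrsch. Verw. Gebiete} 63 (1983).
\bibitem{Bi2} J.-M. Bismut, \emph{Large Deviations and the Malliavin Calculus}, Birkh\"auser, 1984.
\bibitem{CLW} X. Chen, X.-M. Li and B. Wu, Logarithmic heat kernel estimates without curvature restrictions, arXiv:2106.02746.
\bibitem{CHZ} Z.-Q. Chen, Z. Hao and X. Zhang, H\"older regularity and gradient estimates for SDEs driven by cylindrical $\alpha$-stable processes, \emph{Electron. J. Probab.} 25 (2020).
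\bibitem{CZ} Z.-Q. Chen and X. Zhang, Heat kernels and analyticity of non-symmetric jump diffusion semigroups, \emph{Probab. Theory Related Fields} 165 (2016).
\bibitem{DGW} M. De Le\'on-Contreras, I. Gy\"ongy and S. Wu, On solvability of integro-differential equations, \emph{Potential Anal.} 55 (2021).
\bibitem{EL} K.~D. Elworthy and X.-M. Li, Formulae for the derivatives of heat semigroups, \emph{J. Funct. Anal.} 125 (1994).
\bibitem{HPZ} Z. Hao, X. Peng and X. Zhang, H\"ormander's hypoelliptic theorem for nonlocal operators, arXiv:1901.06621.
\bibitem{IW} N. Ikeda and S. Watanabe, \emph{Stochastic Differential Equations and Diffusion Processes}, 2nd ed., North-Holland, 1989.
\bibitem{Is} Y. Ishikawa, Density estimate in small time for jump processes with singular L\'evy measures, \emph{Tohoku Math. J.} 53 (2001).
\bibitem{KKK} M. Kassmann, K.-Y. Kim and T. Kumagai, Heat kernel bounds for nonlocal operators with singular kernels, \emph{J. Math. Pures Appl.} 164 (2022).
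\bibitem{KKS} V. Knopova, A. Kulik and R.~L. Schilling, Construction and heat kernel estimates of general stable-like Markov processes, \emph{Dissertationes Math.} 569 (2021).
\bibitem{KR} T. Kulczycki and M. Ryznar, Transition density estimates for diagonal systems of SDEs driven by cylindrical $\alpha$-stable processes, \emph{ALEA} 15 (2018).
\bibitem{KRS} T. Kulczycki, M. Ryznar and P. Sztonyk, Strong Feller property for SDEs driven by multiplicative cylindrical stable noise, \emph{Potential Anal.} 55 (2021).
\bibitem{Le} R. L\'eandre, Densit\'e en temps petit d'un processus de sauts, \emph{S\'eminaire de Probabilit\'es XXI}, Lecture Notes in Math. 1247, Springer, 1987.
\bibitem{LY} \emph{Li--Yau inequalities on Dirichlet spaces}, preprint, arXiv:2612.09973.
\bibitem{MZ} S. Menozzi and X. Zhang, Heat kernel of supercritical nonlocal operators with unbounded drifts, \emph{J. \'Ec. polytech. Math.} 9 (2022).
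\bibitem{Pi} J. Picard, Density in small time at accessible points for jump processes, \emph{Stochastic Process. Appl.} 67 (1997).
\bibitem{Sh} S.-J. Sheu, Some estimates of the transition density of a nondegenerate diffusion Markov process, \emph{Ann. Probab.} 19 (1991).
\bibitem{Ta} A. Takeuchi, The Bismut--Elworthy--Li type formulae for stochastic differential equations with jumps, \emph{J. Theoret. Probab.} 23 (2010).
\bibitem{Wa} T. Watanabe, Asymptotic estimates of multi-dimensional stable densities and their applications, \emph{Trans. Amer. Math. Soc.} 359 (2007).
\bibitem{Zh} H. Zhang, Derivative formulae and gradient estimates for stochastic Hamiltonian systems with jumps, arXiv:2609.25771.
\end{thebibliography}

\end{document}
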